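\documentclass[aps,pra,onecolumn]{revtex4}

\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{Generalized minimal output entropy conjecture for multimode Gaussian channels:\\ one Gaussian input for all channels}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given independent Bosonic states of finite energy, each on any finite number of modes, we show that there are Gaussian states with the same entropies whose product gives no larger output entropy under all Gaussian channels at once. Without the energy assumption the same is achieved by a sequence of Gaussian states. This proves the generalized minimal output entropy conjecture for all multimode Gaussian channels and all inputs, and extends it to several independent inputs and several outputs. Among the consequences are the entropy photon-number inequality for the two-mode squeezer, a matrix version of it for multiport networks, and a sharp uncertainty relation for states of given entropy.
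\end{abstract}

\maketitle

\section{Introduction}

Converse theorems for optical communication rest on lower bounds for the entropy at the output of Bosonic Gaussian channels~\cite{HW,BOOK}. Giovannetti, Holevo, Lloyd and Maccone~\cite{GHLM} conjectured that, for any such channel, the best bound at fixed input entropy is set by Gaussian inputs. They proved this for the degenerate one-mode channels, and for attenuators of transmissivity $1/k$ whose environment has the entropy of the input. The case of zero input entropy was later settled for phase-insensitive channels~\cite{GHG}. For arbitrary entropy, proofs were found for one-mode phase-insensitive channels~\cite{DTG} and for tensor powers of the entanglement-breaking ones~\cite{DP}. A parallel line of work lets several independent inputs vary. Its central problem was the entropy photon-number inequality (EPnI) for a beam splitter~\cite{GES}, which has a conjectured counterpart for the two-mode squeezer (see Refs.~\cite{DMG,REVIEW}). The quantum entropy power inequalities~\cite{KS,DMG,DMLG} and the inequalities of Brascamp--Lieb type of Ref.~\cite{DT} apply to general linear networks, but they typically become sharp only at infinite temperature.

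The strongest results known to us are very recent. A manuscript by OpenAI~\cite{OAI} proves the beam-splitter EPnI for two inputs of finite energy, and with it the finite-energy conjecture for tensor powers of a thermal attenuator. Beigi and Mehrabi~\cite{BM} treat additive noise and a range of attenuators by a different method, and point out that the beam-splitter EPnI does not directly cover amplifiers. Gao and Adesso~\cite{GA}, in determining the classical capacity of all Gaussian channels, prove a relative entropy inequality with a general Gaussian reference state, for one input of finite energy and one output. The finite-energy case of the conjecture can be extracted from their inequality, and we do not count that case as the new part of this work.

Here we go beyond these results in three directions. First, the channel may act jointly on any number of independent inputs, each with its own prescribed entropy. Second, the Gaussian input can be chosen {\em independently of the channel}: a single one works for all Gaussian channels simultaneously. Third, the energy assumption is removed, as the original conjecture requires. The variational method we use (a penalized minimizer, its second variation, and a thermal balance defect) and the interpolation lemma behind it are due to Ref.~\cite{OAI}. Its use with non-thermal Gaussian references, selected by a stationarity condition, is due to Ref.~\cite{GA}. We add the extension to many inputs and outputs, an argument which selects one Gaussian state for all channels, and an approximation lemma for infinite energy. The classical models for our statements are the Gaussian optimality theorems of Lieb~\cite{LIEB}, Zamir and Feder~\cite{ZF}, Anantharam, Jog and Nair~\cite{AJN}, and Aras and Courtade~\cite{AC}.

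Section~\ref{s:conj} fixes the notation and states the conjecture and the main theorem. Section~\ref{s:special} proves a linear entropy inequality around Gaussian inputs which satisfy a stationarity condition. In Sec.~\ref{s:proof} we deduce from it the main theorem and the conjecture. Explicit inequalities are derived in Sec.~\ref{s:explicit}, and Sec.~\ref{s:conc} concludes.

\section{The conjecture}\label{s:conj}

An $n$-mode system has quadratures $R=(q_1,p_1,\dots,q_n,p_n)^T$ with $[R_a,R_b]=i\Omega_{ab}$. We put $\Lambda=R^TR=2\hat N+n$, where $\hat N$ is the total photon number. A state $\rho$ has {\em finite energy} if $\Tr[\rho\Lambda]<\infty$. Its covariance matrix $V(\rho)$ is normalized to be $\openone/2$ for the vacuum, and $\gamma_V$ is the centered Gaussian state with covariance $V$. We write $S(\rho)$ for the von Neumann entropy, $S(\rho\|\sigma)$ for the relative entropy, $\tr$ for the trace of a finite matrix, and
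\begin{equation}
g(N)=(N+1)\ln(N+1)-N\ln N\;.
\end{equation}
The characteristic function of a trace class operator $X$ is $\chi_X(\xi)=\Tr[XW(\xi)]$, with $W(\xi)=e^{i\xi^TR}$. Up to an output displacement, which changes no entropy and will be omitted, a Gaussian channel acts as
\begin{equation}\label{channel}
\chi_{\Phi(X)}(\xi)=\chi_X(K^T\xi)\,e^{-\xi^TY\xi/2}\;,\qquad Y\pm\tfrac i2(\Omega'-K\Omega K^T)\geqslant0\;,
\end{equation}
so that $V\mapsto KVK^T+Y$. Primes refer to the output, which may have any finite number of modes. We use the following standard facts~\cite{BOOK,WEHRL,CEGH}.

\smallskip\noindent
(F1) The states with $\Tr[\rho\Lambda]\leqslant E$ form a compact set in trace norm. On it $S$ is continuous and at most $n\,g(E/2n)$.

\smallskip\noindent
(F2) A real symmetric $V$ is a covariance matrix iff $V_\pm\equiv V\pm i\Omega/2\geqslant0$. In suitable normal modes $a_\mu$, the state $\gamma_V$ is a product of thermal states with photon numbers $N_\mu=\nu_\mu-1/2$, where $\nu_\mu$ are the symplectic eigenvalues of $V$. The entropy $S(\gamma_V)=\sum_\mu g(N_\mu)$ is nondecreasing in $V$, and $V$ dominates the covariance of some pure Gaussian state. The state $\gamma_V$ is faithful iff $V_\pm>0$. In that case $\gamma_V\propto e^{-R^TGR/2}$ with a {\em Gibbs matrix} $G>0$ depending smoothly on $V$, and $dS(\gamma_V)=\frac12\tr[G\,dV]$.

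\smallskip\noindent
(F3) Every Gaussian channel is obtained by adding modes in the vacuum, applying a Gaussian unitary and discarding modes. Each quadrature maps the domain of $\Lambda^{(l+1)/2}$ boundedly into that of $\Lambda^{l/2}$, for $l=0,1,\dots$. Hence $\Tr[\Phi(\rho)\Lambda^l]\leqslant C\Tr[\rho\Lambda^l]$, with $C$ depending on $\Phi$ and $l$.

\smallskip
The quantity studied in Ref.~\cite{GHLM} is
\begin{equation}
{\cal F}(\Phi;S_0)=\inf\{S(\Phi(\rho)):S(\rho)=S_0\}\;,\qquad 0\leqslant S_0<\infty\;,
\end{equation}
with no restriction on the energy of $\rho$. Already for the degenerate channels treated there the infimum need not be attained, so the general conjecture (version v1 of Ref.~\cite{GHLM}) has to be read as follows.

\stat{Conjecture.} {\em For every Gaussian channel $\Phi$ and every $S_0$,}
\begin{equation}\label{conj}
{\cal F}(\Phi;S_0)=\inf\{S(\Phi(\gamma_V)):S(\gamma_V)=S_0\}\;.
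\end{equation}

Our main result contains Eq.~(\ref{conj}) as the case of one input and one channel.

\stat{Theorem 1.} {\em Let $\rho=\rho_1\otimes\cdots\otimes\rho_k$, where $\rho_i$ is a state of finite entropy on a system $A_i$ of $n_i$ modes.}

{\em (a) If the $\rho_i$ have finite energy, there are Gaussian states $\gamma_i$ with $S(\gamma_i)=S(\rho_i)$ and $V(\gamma_i)\leqslant V(\rho_i)$ such that}
\begin{equation}\label{main}
S(\Phi(\gamma_1\otimes\cdots\otimes\gamma_k))\leqslant S(\Phi(\rho_1\otimes\cdots\otimes\rho_k))
\end{equation}
{\em for every Gaussian channel $\Phi$ with input $A_1\cdots A_k$.}

{\em (b) Without the energy assumption, there are sequences of Gaussian states $\gamma_i^{(l)}$ with $S(\gamma_i^{(l)})=S(\rho_i)$ such that, for every such $\Phi$,}
\begin{equation}
\limsup_{l\to\infty}S(\Phi(\gamma_1^{(l)}\otimes\cdots\otimes\gamma_k^{(l)}))\leqslant S(\Phi(\rho))\;.
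\end{equation}

The modes within each $A_i$ may be arbitrarily entangled. It is well known that the Gaussian state with the covariance of $\rho$ bounds all the entropies $S(\Phi(\rho))$ from above. Part (a) supplies a Gaussian state with the entropy of $\rho$ which bounds them all from below.

\section{A special case: stationary Gaussian inputs}\label{s:special}

Let $\gamma=\gamma_1\otimes\cdots\otimes\gamma_k$ be a product of faithful centered Gaussian states, with covariances $V_i$ and Gibbs matrices $G_i$, and put $V=\bigoplus_iV_i$. Let $\Phi_1,\dots,\Phi_r$ be Gaussian channels on $A_1\cdots A_k$, with matrices split by inputs as $K_j=(K_{j1},\dots,K_{jk})$. Assume that each $\Phi_j(\gamma)$ is faithful, with covariance $V_j'$ and Gibbs matrix $G_j'$.

\stat{Theorem 2.} {\em Let $c_j>0$ and $d_i\geqslant0$ be such that}
\begin{equation}\label{H}
H_i\equiv d_iG_i-\sum_jc_jK_{ji}^TG_j'K_{ji}\geqslant0\;,\qquad i=1,\dots,k\;.
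\end{equation}
{\em Then every product state $\rho=\rho_1\otimes\cdots\otimes\rho_k$ of finite energy satisfies}
\begin{equation}\label{linear}
\sum_jc_j\big[S(\Phi_j(\rho))-S(\Phi_j(\gamma))\big]+\frac12\sum_i\tr\big[H_i(V(\rho_i)-V_i)\big]\geqslant\sum_id_i\big[S(\rho_i)-S(\gamma_i)\big]\;.
\end{equation}

By (F2), the definition of $H_i$ says that the two sides of Eq.~(\ref{linear}) agree to first order for Gaussian $\rho$ near $\gamma$. The case $k=r=1$ is essentially Proposition~2 of Ref.~\cite{GA}, and the case of a beam splitter with thermal references is equivalent to the EPnI of Ref.~\cite{OAI}.

We need two lemmas. The first is the four-weight interpolation theorem of Ref.~\cite{OAI}, in dual form. We include a condensed version of the proof given there. Let $\ell(x,y)=(x-y)/(\ln x-\ln y)$, with $\ell(x,x)=x$, be the logarithmic mean. Let ${\cal I},{\cal J}$ be disjoint countable sets, and $T$ a linear map from finitely supported functions on ${\cal I}$ to functions on ${\cal J}$. Call a strictly positive function $w$ on ${\cal I}\cup{\cal J}$ {\em admissible} if
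\begin{equation}\label{adm}
\sum_{\cal J}|Tz|^2/w\leqslant\sum_{\cal I}|z|^2/w\qquad\mbox{for all finitely supported $z$}\;.
\end{equation}

\stat{Lemma 1}~\cite{OAI}{\bf .} {\em Let $\lambda_\pm,p_\pm$ be strictly positive functions on ${\cal I}\cup{\cal J}$. If the four weights $P_\pm=\ell(\lambda_+,\lambda_-)\,p_\pm$ and $Q_\pm=\lambda_\pm\,\ell(p_+,p_-)$ are admissible, so is $F=\ell(\lambda_+p_+,\lambda_-p_-)$.}

\step{Proof:} Equation~(\ref{adm}) says that the matrix $w^{-1/2}Tw^{1/2}$ is a contraction. It is therefore equivalent to
\begin{equation}\label{adm2}
\sum_{\cal I}w\,|T^\dag\zeta|^2\leqslant\sum_{\cal J}w\,|\zeta|^2\qquad\mbox{for all finitely supported $\zeta$}\;.
\end{equation}
Thus admissibility is preserved by positive sums and integrals of weights, and by positive sums and integrals of their reciprocals.

Put $w_0=\ell(\lambda_+,\lambda_-)\ell(p_+,p_-)$, $x=\frac12\ln(\lambda_+/\lambda_-)$, $y=\frac12\ln(p_+/p_-)$, $f_x=x/\sinh x$ and $b_x=x\coth x$. Then
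\begin{equation}
Q_\pm=w_0(b_x\pm x)\;,\qquad P_\pm=w_0(b_y\pm y)\;,\qquad F=w_0\,\frac{yb_x+xb_y}{x+y}\;,\qquad b_x^2=f_x^2+x^2\;.
\end{equation}
The identities
\begin{equation}
\frac1{w_0}=\int_0^1\frac{du}{uP_++(1-u)P_-}\;,\qquad w_0f_y^2=\int_0^1\frac{du}{u/P_++(1-u)/P_-}
\end{equation}
show that $w_0$ and $w_0f_y^2$ are admissible, and likewise $w_0f_x^2$.

Define $B$ on $(0,1]$ by $B(f_x^2)=b_x$. We claim that $-B'$ is a Stieltjes function, i.e. of the form $c+\int_{[0,\infty)}d\mu(t)/(s+t)$ with $c\geqslant0$ and $\mu\geqslant0$. Consider
\begin{equation}
h(t)=\ln\frac{\sinh\sqrt t}{\sqrt t}=\sum_{l\geqslant1}\ln\Big(1+\frac t{\pi^2l^2}\Big)\;,\qquad\Re t>-\pi^2\;.
\end{equation}
It is injective on this half-plane because $\Re h'>0$, and $\Im h$ has the sign of $\Im t$. One has $|\Re h|\to\infty$ as $t\to\infty$ or $t\to-\pi^2$, and $|\Im h|>\pi/2$ at the other boundary points. The image of $h$ thus meets the strip $|\Im h|<\pi/2$ in a nonempty, open and relatively closed set, and so contains it. Therefore $t(s)=h^{-1}(-\frac12\ln s)$ is holomorphic on $\mathbb C\setminus(-\infty,0]$, and so is
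\begin{equation}
B(s)=1+\sum_{l\geqslant1}\frac{2t(s)}{t(s)+\pi^2l^2}\;.
\end{equation}
This function is real for $s>0$, has $\Im B<0$ for $\Im s>0$, and $B(1)=1$. The Nevanlinna representation of $-B$ then shows that $\phi(s)=(B(s)-1)/(1-s)$ is a nonzero Stieltjes function. Hence so is $1/(s\phi(s))$ (Ref.~\cite{SSV}, Chaps.~6 and 7). Differentiating $B(f_x^2)=b_x$ gives $-2B'(s)=1/s+1/(s\phi(s))$, which proves the claim.

It follows that the weight $w_1$ defined by
\begin{equation}
\frac1{w_1}=-\frac1{2w_0}\int_0^1B'\big(uf_x^2+(1-u)f_y^2\big)\,du
\end{equation}
is admissible. Indeed $1/w_1$ is a positive superposition of the reciprocals of $w_0$ and of $uw_0f_x^2+(1-u)w_0f_y^2+tw_0$. For $x^2\neq y^2$ we have $w_1=-2w_0(f_x^2-f_y^2)/(b_x-b_y)$, so that $P_++P_-+Q_++Q_-+w_1=2w_0(x^2-y^2)/(b_x-b_y)$. Consequently
\begin{align}
&\min_{\alpha\in\mathbb C}\big[(P_++Q_-)|1+\alpha|^2+(P_-+Q_+)|1-\alpha|^2+w_1|\alpha|^2\big]\nonumber\\
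&\qquad=2w_0\Big[b_x+b_y-\frac{(x-y)(b_x-b_y)}{x+y}\Big]=4F\;,
\end{align}
and by continuity the minimum is $4F$ also for $x^2=y^2$. Given $\zeta$, let $\zeta'=\alpha\zeta$ with the pointwise minimizer $\alpha$. Then
\begin{align}
4\sum_{\cal I}F|T^\dag\zeta|^2&\leqslant\sum_{\cal I}\big[(P_++Q_-)|T^\dag(\zeta+\zeta')|^2+(P_-+Q_+)|T^\dag(\zeta-\zeta')|^2+w_1|T^\dag\zeta'|^2\big]\nonumber\\
&\leqslant4\sum_{\cal J}F|\zeta|^2\;,
\end{align}
where Eq.~(\ref{adm2}) was applied to each of the three terms. $\blacksquare$

\medskip
For $0<\eta<1$, let ${\cal E}_\eta$ be the attenuator of transmissivity $\eta$ on every mode, whose environment $\gamma_E$ is thermal with one photon per mode. We call a Gaussian channel {\em regular} if it has the form ${\cal E}_\eta\circ\Phi$ with $\Phi$ Gaussian. By (F1), $S({\cal E}_\eta(\omega))\to S(\omega)$ as $\eta\to1$ whenever $\omega$ has finite energy.

\stat{Lemma 2.} {\em If $\omega$ has finite energy, then $\tau={\cal E}_\eta(\omega)$ is faithful, and there is a constant $C$ such that $\Tr[\sigma(-\ln\tau)]\leqslant C\Tr[\sigma\Lambda]$ for all states $\sigma$.}

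\step{Proof:} Put $\kappa=1/(1-\eta)$. The formula $\chi_{\Theta(\sigma)}(\xi)=\chi_\sigma(\sqrt\kappa\,\xi)\,\chi_\omega(-\sqrt{\kappa-1}\,\xi)$ defines a channel $\Theta$, namely an amplifier of gain $\kappa$ whose environment is the transpose of $\omega$, up to a phase rotation. Since $\chi_\tau(\xi)=\chi_\omega(\sqrt\eta\,\xi)\chi_{\gamma_E}(\sqrt{1-\eta}\,\xi)$, Parseval's identity gives $\Tr[\sigma\tau]=\kappa^n\Tr[\Theta(\sigma)\gamma_E]$. Hence $\tau\geqslant\Theta^*(\gamma_E)$. Operator monotonicity of the logarithm and Jensen's inequality for the unital map $\Theta^*$~\cite{CHOI} give $-\ln(\tau+s)\leqslant\Theta^*(-\ln(\gamma_E+s))$ for $s>0$. Letting $s\to0$,
\begin{equation}
\Tr[\sigma(-\ln\tau)]\leqslant\Tr[\Theta(\sigma)(-\ln\gamma_E)]\leqslant C\Tr[\sigma\Lambda]\;,
\end{equation}
because $-\ln\gamma_E$ is affine in $\Lambda$ and $\omega$ has finite energy. Finiteness on a dense set of vectors excludes a kernel of $\tau$. $\blacksquare$

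\step{Proof of Theorem 2:} We may assume that all $\Phi_j$ are regular and all $H_i>0$, so that $d_i>0$. Indeed, replace $d_i$ by $d_i+u$ with $u>0$, and $\Phi_j$ by ${\cal E}_\eta\circ\Phi_j$ with $\eta$ close to $1$. The general case follows by letting $\eta\to1$ and then $u\to0$. For a regular channel Eq.~(\ref{channel}) gives $V'_{j\pm}>K_jV_\pm K_j^T$. Hence there is $\theta\in(0,1)$ such that, for all $i$ and $j$,
\begin{equation}\label{theta}
K_j^T(V_{j\pm}')^{-1}K_j\leqslant\theta\,V_\pm^{-1}\;,\qquad\sum_jc_jK_{ji}^TG_j'K_{ji}\leqslant\theta\,d_iG_i\;.
\end{equation}

\step{Step 1: a penalized minimizer.} Put $\hat H_i=R_i^TH_iR_i/2$. For $0\leqslant\epsilon\leqslant1$ define, on product states of finite energy,
\begin{equation}
\Psi_\epsilon(\rho)=\sum_jc_jS(\Phi_j(\rho))+\sum_i\Big\{\Tr[\rho_i(\hat H_i+\epsilon\Lambda^3)]-d_iS(\rho_i)\Big\}\;.
\end{equation}
Equation~(\ref{linear}) is invariant under displacements, and for centered states it reads $\Psi_0(\rho)\geqslant\Psi_0(\gamma)$. So it suffices to show that $\gamma$ minimizes $\Psi_0$.

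Since $H_i>0$ and the entropy grows logarithmically with the energy, the states with $\Psi_\epsilon(\rho)\leqslant\Psi_1(\gamma)$ obey an energy bound independent of $\epsilon$. By (F1) and lower semicontinuity of the moments, $\Psi_\epsilon$ has a minimizer obeying this bound. Fix $\epsilon>0$, let $\rho$ denote this minimizer from now on, and put
\begin{equation}
\tau_j=\Phi_j(\rho)\;,\qquad\Phi_{ji}(X)=\Phi_j(\rho_1\otimes\cdots\otimes\rho_{i-1}\otimes X\otimes\rho_{i+1}\otimes\cdots\otimes\rho_k)\;.
\end{equation}
By Lemma~2 and (F3), the formula $\Tr[\sigma B_i]=\sum_jc_j\Tr[\Phi_{ji}(\sigma)(-\ln\tau_j)]$ defines a quadratic form with $0\leqslant B_i\leqslant C\Lambda$. The form sum $h_i=\epsilon\Lambda^3+\hat H_i+B_i$ is closed on the domain of $\Lambda^{3/2}$. As $h_i\geqslant\epsilon\Lambda^3$, it has discrete spectrum and $\Tr e^{-sh_i}<\infty$ for all $s>0$.

Now $S(\Phi_{ji}(\sigma))\leqslant\Tr[\Phi_{ji}(\sigma)(-\ln\tau_j)]$, with equality at $\sigma=\rho_i$. Therefore $\rho_i$ also minimizes $\Tr[\sigma h_i]-d_iS(\sigma)$, and the Gibbs variational principle gives $\rho_i\propto e^{-h_i/d_i}$. In particular $\rho_i$ is faithful and $-\ln\rho_i\leqslant C\Lambda^3$. If $h_i\psi=E\psi$ with $\|\psi\|=1$, then for $\varphi$ in the form domain
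\begin{equation}
\epsilon\,|\langle\Lambda^{3/2}\varphi|\Lambda^{3/2}\psi\rangle|\leqslant\big(E+C\|\Lambda^{1/2}\psi\|\big)\|\Lambda^{1/2}\varphi\|\;.
\end{equation}
Since $\|\Lambda^{1/2}\psi\|^2\leqslant E/\epsilon$, this gives $\|\Lambda^{5/2}\psi\|\leqslant C_\epsilon(1+E)$. Summing with the Gibbs weights we get $\Tr[\rho_i\Lambda^5]<\infty$, and by (F3) the same holds for $\tau_j$.

Let $\mathfrak T_l$ be the linear span of the states with $\Tr[\sigma\Lambda^l]<\infty$. Equivalently, it consists of the operators $\Lambda^{-l/2}X\Lambda^{-l/2}$ with $X$ of trace class. Traces against forms bounded by $C\Lambda^l$ extend to $\mathfrak T_l$ by linearity. The Gibbs form of $\rho_i$ then yields, for traceless $X\in\mathfrak T_3$,
\begin{equation}\label{EL}
d_i\Tr[X(-\ln\rho_i)]=\Tr[X(\hat H_i+\epsilon\Lambda^3)]+\sum_jc_j\Tr[\Phi_{ji}(X)(-\ln\tau_j)]\;.
\end{equation}

\step{Step 2: two contraction estimates.} For a faithful state $\omega$ with eigenvalues $p_m$, and an operator with matrix elements $X_{mm'}$ in a fixed eigenbasis of $\omega$, define
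\begin{equation}
\|X\|^2_{\omega,0}=\sum_{m,m'}\frac{|X_{mm'}|^2}{\ell(p_m,p_{m'})}\;,\qquad
\|X\|^2_{\omega,+}=\sum_{m,m'}\frac{|X_{mm'}|^2}{p_{m'}}\;,\qquad
\|X\|^2_{\omega,-}=\sum_{m,m'}\frac{|X_{mm'}|^2}{p_m}\;.
\end{equation}
Call an operator $X$ on $A_i$ {\em finite} if it has finitely many nonzero elements in the eigenbasis of $\rho_i$. Put $X^\circ=X-\rho_i\Tr X$ and $T_{ji}X=\Phi_{ji}(X^\circ)$. In each of the three norms of $\rho_i$ one has $\|X^\circ\|^2=\|X\|^2-|\Tr X|^2$. We claim that, for finite operators,
\begin{align}
\sum_jc_j\|T_{ji}X\|^2_{\tau_j,0}&\leqslant d_i\|X\|^2_{\rho_i,0}&&\mbox{for each input $i$}\;,\label{hess}\\
\Big\|\sum_iT_{ji}X_i\Big\|^2_{\tau_j,\pm}&\leqslant\sum_i\|X_i\|^2_{\rho_i,\pm}&&\mbox{for each output $j$}\;.\label{indep}
\end{align}

Equation~(\ref{hess}) expresses minimality. The norms in it split over Hermitian and anti-Hermitian parts, so let $X$ be Hermitian. Then $\pm X^\circ\leqslant C\rho_i$, and $\rho_i\pm sX^\circ$ are allowed competitors for small $s$. Each consists of a finite block and a multiple of the remaining part of $\rho_i$, so a finite-dimensional expansion gives
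\begin{equation}
2S(\rho_i)-S(\rho_i+sX^\circ)-S(\rho_i-sX^\circ)=s^2\|X^\circ\|^2_{\rho_i,0}+o(s^2)\;.
\end{equation}
With $Z=T_{ji}X$, the corresponding difference at output $j$ equals $S(\tau_j+sZ\|\tau_j)+S(\tau_j-sZ\|\tau_j)$. Apply the channel which keeps the block of the first $L$ eigenvectors of $\tau_j$ and sends the rest to one extra level. By monotonicity of the relative entropy, the difference is at least $s^2$ times the part of $\|Z\|^2_{\tau_j,0}$ with $m,m'\leqslant L$, up to $o(s^2)$. The second difference of $\Psi_\epsilon$ is nonnegative, and its linear terms cancel. Letting $s\to0$ and then $L\to\infty$ proves Eq.~(\ref{hess}).

Equation~(\ref{indep}) expresses independence. We have $\sum_iT_{ji}X_i=\Phi_j(\rho O)$, where $O=\sum_i(\rho_i^{-1}X_i-\Tr X_i)$ is bounded. The summands of $O$ act on different inputs and have zero mean, so $\Tr[O^\dag\rho O]=\sum_i\|X_i^\circ\|^2_{\rho_i,-}$. For bounded $Z$, the Cauchy--Schwarz inequality and $\Phi_j^*(Z)\Phi_j^*(Z)^\dag\leqslant\Phi_j^*(ZZ^\dag)$ give
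\begin{equation}
|\Tr[Z^\dag\Phi_j(\rho O)]|^2\leqslant\Tr[\tau_jZZ^\dag]\;\Tr[O^\dag\rho O]\;.
\end{equation}
Optimizing over $Z$ with finitely many nonzero elements in the eigenbasis of $\tau_j$ proves the case $-$. The case $+$ follows by taking adjoints.

We now displace each $\rho_i$ to zero mean, and keep the symbols $\rho_i,\tau_j,\Phi_{ji},T_{ji}$ for the displaced objects. Gaussian channels map displacements to displacements, so Eqs.~(\ref{hess}) and (\ref{indep}) persist, as do the bounds on moments and logarithms. Equation~(\ref{EL}) holds with $R_i$ replaced by $R_i+\bar R_i$ in $\hat H_i+\epsilon\Lambda^3$. The former means $\bar R_i$ are bounded uniformly in $\epsilon$.

\step{Step 3: contraction of the defect.} Consider any faithful Gaussian reference $\gamma_V$. List its normal mode operators $a_\mu,a_\mu^\dag$ as the components $\mathsf a_\alpha$ of a vector $UR$, with $U$ an invertible complex matrix. Let $(\lambda_{\alpha+},\lambda_{\alpha-})$ be $(N_\mu+1,N_\mu)$ for $a_\mu$ and $(N_\mu,N_\mu+1)$ for $a_\mu^\dag$. The second moments and the Gibbs form of a thermal state give
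\begin{equation}\label{diag}
V_\pm^{-1}=U^\dag\diag(1/\lambda_{\alpha\pm})\,U\;,\qquad G=U^\dag\diag\big(1/\ell(\lambda_{\alpha+},\lambda_{\alpha-})\big)\,U\;.
\end{equation}
The {\em defect} of a finite-energy state $\omega$ is the vector of trace class operators $J(\omega)=\frac12\{R,\omega\}-iV\Omega^{-1}[R,\omega]$. From the commutation relations,
\begin{equation}\label{defect}
\chi_{J(\omega)}(\xi)=-i(\nabla+V\xi)\chi_\omega(\xi)\;,\qquad(UJ(\omega))_\alpha=\pm(\lambda_{\alpha+}\mathsf a_\alpha\omega-\lambda_{\alpha-}\omega\,\mathsf a_\alpha)\;,
\end{equation}
with the upper sign for $a_\mu$ and the lower one for $a_\mu^\dag$. For faithful $\omega$ we measure the defect by
\begin{equation}\label{I}
I(\omega)=\frac12\sum_{\alpha,m,m'}\frac{|\langle m|(UJ(\omega))_\alpha|m'\rangle|^2}{\ell(\lambda_{\alpha+}p_{m'},\lambda_{\alpha-}p_m)}\;.
\end{equation}
We use the reference $\gamma_i$ for $\rho_i$ and the reference $\Phi_j(\gamma)$ for $\tau_j$.

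Let $z=(z_1,\dots,z_k)$, where $z_i$ is a vector of $2n_i$ operators on $A_i$, and define
\begin{equation}
(Tz)_j=\sum_iK_{ji}\,T_{ji}z_i\;.
\end{equation}
Here $K_{ji}$ acts on the vector index and $T_{ji}$ on each component. The $J(\rho_i)$ are traceless because the $\rho_i$ are centered. Equations~(\ref{channel}) and (\ref{defect}), together with $V_j'=K_jVK_j^T+Y_j$, then show that
\begin{equation}\label{inter}
J(\tau_j)=\sum_iK_{ji}\,T_{ji}J(\rho_i)\;.
\end{equation}

Let the squared norm of a vector of operators be the sum over its components, and let $z$ have finite components. Using first Eq.~(\ref{indep}) and then the second inequality in Eq.~(\ref{theta}),
\begin{align}
\sum_jc_j\|(G_j')^{1/2}(Tz)_j\|^2_{\tau_j,\pm}&\leqslant\sum_{i,j}c_j\|(G_j')^{1/2}K_{ji}z_i\|^2_{\rho_i,\pm}\nonumber\\
&\leqslant\theta\sum_id_i\|G_i^{1/2}z_i\|^2_{\rho_i,\pm}\;.\label{P}
\end{align}
Using first the other inequality in Eq.~(\ref{theta}) and then Eq.~(\ref{hess}),
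\begin{align}
\sum_jc_j\|(V_{j\pm}')^{-1/2}(Tz)_j\|^2_{\tau_j,0}&\leqslant\theta\sum_{i,j}c_j\|T_{ji}V_{i\pm}^{-1/2}z_i\|^2_{\tau_j,0}\nonumber\\
&\leqslant\theta\sum_id_i\|V_{i\pm}^{-1/2}z_i\|^2_{\rho_i,0}\;.\label{Q}
\end{align}
In each chain one estimate separates the inputs and the other sums over the outputs. This is what allows $k$ and $r$ to be arbitrary.

To apply Lemma~1, describe $z$ by the coordinates $\langle m|(U_iz_i)_\alpha|m'\rangle$, indexed by ${\cal I}=\{(i,\alpha,m,m')\}$. Describe $Tz$ in the same way, with ${\cal J}=\{(j,\alpha,m,m')\}$. Take $\lambda_\pm=\lambda_{\alpha\pm}$. Take $(p_+,p_-)=(p_{m'},p_m)/(\theta d_i)$ on ${\cal I}$ and $(p_+,p_-)=(p_{m'},p_m)/c_j$ on ${\cal J}$, with the eigenvalues of $\rho_i$ and of $\tau_j$ respectively. By Eq.~(\ref{diag}), Eq.~(\ref{P}) says that $P_\pm$ are admissible and Eq.~(\ref{Q}) says that $Q_\pm$ are. Hence $F$ is admissible.

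Apply this to the compressions of $J(\rho_i)$ to the first $L$ eigenvectors of $\rho_i$. They converge in trace norm, so by Eq.~(\ref{inter}) their images converge to $J(\tau_j)$ in each coordinate. Fatou's lemma gives
\begin{equation}\label{contract}
\sum_jc_jI(\tau_j)\leqslant\theta\sum_id_iI(\rho_i)\;.
\end{equation}

\step{Step 4: the opposite estimate.} The generator of relaxation toward $\gamma_V$ is
\begin{equation}
{\cal L}(\omega)=\sum_\alpha\lambda_{\alpha+}\Big(\mathsf a_\alpha\omega\,\mathsf a_\alpha^\dag-\tfrac12\{\mathsf a_\alpha^\dag\mathsf a_\alpha,\omega\}\Big)\;,\qquad\chi_{{\cal L}(\omega)}(\xi)=-\tfrac12\,\xi^T(\nabla+V\xi)\chi_\omega(\xi)\;.
\end{equation}
Its dual acts on the Weyl symbols of polynomials in $R$ as $-\frac12x^T\nabla+\frac12\nabla^TV\nabla$. Write ${\cal L}_i$ and ${\cal L}_j'$ for the input and output generators. Comparing characteristic functions,
\begin{equation}\label{interL}
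\sum_i\Phi_{ji}({\cal L}_i(\rho_i))={\cal L}_j'(\tau_j)\;.
\end{equation}

Suppose that $\omega$ is centered and faithful, with $-\ln\omega\leqslant C\Lambda^l$ and $\Tr[\omega\Lambda^{l+2}]<\infty$. This holds for $\rho_i$ with $l=3$ and for $\tau_j$ with $l=1$. Then $\Lambda^{l/2}R_aR_b\,\omega^{1/2}$ is Hilbert--Schmidt, so every term of ${\cal L}(\omega)$ lies in $\mathfrak T_l$ and the following sums converge absolutely. The operators $a_\mu$ and $a_\mu^\dag$ contribute equally to Eq.~(\ref{I}), and we find
\begin{align}
I(\omega)&=\sum_{\mu,m,m'}|\langle m|a_\mu|m'\rangle|^2\,\big[(N_\mu+1)p_{m'}-N_\mu p_m\big]\Big[\ln\frac{p_{m'}}{p_m}+\ln\frac{N_\mu+1}{N_\mu}\Big]\nonumber\\
&=\Tr[{\cal L}(\omega)(-\ln\omega)]+\tfrac12\tr[G(V(\omega)-V)]<\infty\;.\label{production}
\end{align}

Insert $X={\cal L}_i(\rho_i)$ into the displaced form of Eq.~(\ref{EL}), sum over $i$, and use Eqs.~(\ref{interL}) and (\ref{production}). With $\Delta_i=V(\rho_i)-V_i$, the shifted $\hat H_i$ contributes $-\frac12\tr[H_i\Delta_i]$. Its linear part contributes nothing, because $\rho_i$ is centered. Also $V(\tau_j)-V_j'=\sum_iK_{ji}\Delta_iK_{ji}^T$. By Eq.~(\ref{H}) all terms containing $\Delta_i$ cancel, which leaves
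\begin{equation}\label{balance}
\sum_id_iI(\rho_i)-\sum_jc_jI(\tau_j)=\epsilon\sum_i\Tr\big[\rho_i\,{\cal L}_i^*(\bar\Lambda_i^3)\big]\;,\qquad\bar\Lambda_i=(R_i+\bar R_i)^T(R_i+\bar R_i)\;.
\end{equation}
The operator ${\cal L}_i^*(\bar\Lambda_i^3)$ equals $-3\Lambda^3$ plus a polynomial in $R_i$ of degree at most five, whose coefficients are bounded uniformly in $\epsilon$. By (F3) and the Cauchy--Schwarz inequality, the mean of this polynomial is at most $C\langle\Lambda^3\rangle^{1/2}\langle\Lambda^2\rangle^{1/2}\leqslant C\langle\Lambda^3\rangle^{5/6}$. So the right side of Eq.~(\ref{balance}) is at most $C_0\epsilon$, with $C_0$ independent of $\epsilon$. Together with Eq.~(\ref{contract}) this gives
\begin{equation}\label{small}
(1-\theta)\sum_id_iI(\rho_i)\leqslant C_0\,\epsilon\;.
\end{equation}

\step{Step 5: removing the penalty.} Since $\ell(x,y)\leqslant(x+y)/2$ and $W(\xi)$ is unitary, the Cauchy--Schwarz inequality gives
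\begin{equation}
|\Tr[(U_iJ(\rho_i))_\alpha W(\xi)]|^2\leqslant(\lambda_{\alpha+}+\lambda_{\alpha-})\,I(\rho_i)\;.
\end{equation}
By Eqs.~(\ref{defect}) and (\ref{small}), the gradient of $e^{\xi^TV_i\xi/2}\chi_{\rho_i}(\xi)$ tends to zero locally uniformly as $\epsilon\to0$. This function equals $1$ at the origin, so $\chi_{\rho_i}\to\chi_{\gamma_i}$ pointwise. The energies are bounded, so (F1) gives $\rho_i\to\gamma_i$ in trace norm and $\liminf_{\epsilon\to0}\Psi_0(\rho)\geqslant\Psi_0(\gamma)$.

Centering does not increase $\Psi_0$. Hence every product state $\sigma$ with bounded photon number satisfies $\Psi_\epsilon(\sigma)\geqslant\min\Psi_\epsilon\geqslant\Psi_0(\rho)$, and in the limit $\Psi_0(\sigma)\geqslant\Psi_0(\gamma)$. For a general product state of finite energy, truncate each factor in photon number and normalize. The first and second moments converge, and by (F1) so do the entropies. $\blacksquare$

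\section{Proof of the conjecture for arbitrary Gaussian channels}\label{s:proof}

To use Theorem~2 we must choose the reference $\gamma$ and the coefficients. We obtain both by minimizing an exponential penalty for the violation of the inequalities we want.

\step{Proof of Theorem 1(a):} Fix regular channels $\Phi_1,\dots,\Phi_r$ and $t>0$. For covariance matrices $V_1,\dots,V_k$, with $V=\bigoplus_iV_i$, put
\begin{equation}
x_j=S(\Phi_j(\gamma_V))-S(\Phi_j(\rho))\;,\qquad y_i=S(\rho_i)-S(\gamma_{V_i})\;,\qquad Z_i=V_i-V(\rho_i)\;,
\end{equation}
and consider
\begin{equation}\label{penalty}
E_t(V)=\sum_je^{tx_j}+\sum_ie^{ty_i}+\sum_i\tr e^{tZ_i}\;.
\end{equation}
This function is continuous and diverges as $V\to\infty$, so it has a minimizer.

At the minimizer each $\gamma_{V_i}$ is faithful. Otherwise, replacing $V_i$ by $(1+s)V_i$ would lower $y_i$ by at least $g(s/2)$, which is of order $s\ln(1/s)$. The other terms would change only by $O(s)$, because the outputs of regular channels are faithful. This would lower $E_t$.

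The gradient of $E_t$ therefore vanishes at the minimizer. By (F2) this is exactly Eq.~(\ref{H}), with
\begin{equation}
c_j=e^{tx_j}\;,\qquad d_i=e^{ty_i}\;,\qquad H_i=2e^{tZ_i}>0\;.
\end{equation}
Theorem~2 now gives
\begin{equation}
\sum_jx_je^{tx_j}+\sum_iy_ie^{ty_i}+\sum_i\tr[Z_ie^{tZ_i}]\leqslant0\;.
\end{equation}
The left side is a sum of $L=r+k+2\sum_in_i$ terms $ue^{tu}$, where $u$ runs over the $x_j$, the $y_i$ and the eigenvalues of the $Z_i$. Each term is at least $-1/(et)$, and at least $u$. Hence every $u$ is at most $L/(et)$. As $t\to\infty$ the minimizers stay bounded, and any limit point satisfies $x_j\leqslant0$, $y_i\leqslant0$ and $Z_i\leqslant0$.

Consider the compact set of all $(V_1,\dots,V_k)$ with $V_i\leqslant V(\rho_i)$ and $S(\gamma_{V_i})\geqslant S(\rho_i)$. Each regular channel defines a closed subset by the condition $S(\Phi(\gamma_V))\leqslant S(\Phi(\rho))$. We have shown that any finitely many of these subsets intersect, so all of them have a common point $V$. Letting $\eta\to1$ in ${\cal E}_\eta\circ\Phi$, this $V$ satisfies the condition for every Gaussian channel.

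Finally, move each $V_i$ along a segment toward a pure covariance below it, until $S(\gamma_{V_i})=S(\rho_i)$. By (F2) no output entropy increases. $\blacksquare$

\medskip
At infinite energy the entropy is only lower semicontinuous, which is the wrong direction for an approximation argument. The next lemma provides an approximation along which it is continuous. For any state $\rho$ and $s>0$ put
\begin{equation}
\rho^{[s]}=e^{-s\hat N}\rho\,e^{-s\hat N}\big/\Tr[\rho\,e^{-2s\hat N}]\;.
\end{equation}
This state has finite energy and tends to $\rho$ in trace norm as $s\to0$. If $\rho$ is a product of states $\rho_i$, then $\rho^{[s]}$ is the product of the $\rho_i^{[s]}$.

\stat{Lemma 3.} {\em If $\Phi$ is a Gaussian channel and $S(\Phi(\rho))<\infty$, then $S(\Phi(\rho^{[s]}))\to S(\Phi(\rho))$ as $s\to0$.}

\step{Proof:} By (F3), $\tau\equiv\Phi(\rho)=\Tr_E\omega$, where $\omega={\cal U}(\rho\otimes|0\rangle\langle0|)\,{\cal U}^\dag$ is a state of the output $B$ and an environment $E$, and ${\cal U}$ is a Gaussian unitary on $n'$ modes. Let $\hat N'$ count the photons in all these modes, and put $M_s={\cal U}e^{-s\hat N'}{\cal U}^\dag$. Since the added modes are in the vacuum, $\Phi(\rho^{[s]})$ equals $\Tr_E[M_s\omega M_s]$ up to a factor tending to $1$. The Weyl expansion of a thermal state gives
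\begin{equation}
M_s=(1+e^{-s})^{-n'}\int f(\xi_B,\xi_E)\;W(\delta\xi_B)\otimes W(\delta\xi_E)\;d\xi_B\,d\xi_E\;,\qquad\delta=\sqrt{\tanh(s/2)}\;.
\end{equation}
Here $f$ is $(2\pi)^{-n'}e^{-|\xi|^2/4}$ composed with a symplectic map, and it does not depend on $s$.

Expand the Schwartz function $f$ in products of Hermite functions of $\xi_B$ and of $\xi_E$, ordered by degree. The coefficients decay faster than any power, while the $L^1$ norms of Hermite functions grow at most polynomially. Hence
\begin{equation}
M_s=\sum_{l\geqslant1}w_l\,X_l\otimes X_l'\;,
\end{equation}
where $X_l,X_l'$ are contractions depending on $s$, and the numbers $w_l\geqslant0$ are independent of $s$ and decay faster than any power of $l$. The operator Cauchy--Schwarz inequality gives
\begin{equation}
\Tr_E[M_s\omega M_s]\leqslant\Big(\sum_lw_l\Big)\sum_lw_lX_l\tau X_l^\dag=\Big(\sum_lw_l\Big)\,{\sf X}\Big(\bigoplus_l\sqrt{w_l}\,\tau\Big){\sf X}^\dag\;,
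\end{equation}
where the row operator ${\sf X}=(w_l^{1/4}X_l)_l$ has $\|{\sf X}\|^2\leqslant\sum_l\sqrt{w_l}$.

Let $\mu_m$ be the decreasingly ordered eigenvalues of $\bigoplus_l\sqrt{w_l}\,\tau$. They are summable, and $\sum_m\mu_m|\ln\mu_m|<\infty$ because $S(\tau)<\infty$. By the min-max principle, the $m$-th eigenvalue of $\Phi(\rho^{[s]})$ is at most $C\mu_m$, uniformly for small $s$. It also converges to the $m$-th eigenvalue of $\tau$. Since $-x\ln x$ increases on $[0,1/e]$, dominated convergence proves the claim. $\blacksquare$

\step{Proof of Theorem 1(b):} Apply part (a) to $\rho^{[1/l]}$, and use Lemma~3 both for $\Phi$ and for the partial traces onto the $A_i$. We obtain Gaussian states which satisfy the required bound for every $\Phi$, and whose entropies tend to $S(\rho_i)$.

It remains to make the entropies exact. The function
\begin{equation}\label{varphi}
\varphi(v)=g(e^v-1/2)\;,\qquad v\geqslant-\ln2\;,
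\end{equation}
has derivative $\nu\ln\frac{\nu+1/2}{\nu-1/2}$ at $\nu=e^v$, which decreases to $1$. So multiplying a covariance matrix by $1+u$ raises the entropy per mode by at least $\ln(1+u)$ and at most $g(u/2)$. Choose $u_l\to0$ such that, after this scaling, the $i$-th input has entropy at least $S(\rho_i)$ for all $i$. Since $(1+u)KVK^T+Y\leqslant(1+u)(KVK^T+Y)$, each output entropy grows by $o(1)$. Then lower the covariances as at the end of part (a). $\blacksquare$

\stat{Corollary 1.} {\em The conjecture {\em(\ref{conj})} holds for every Gaussian channel, and the infimum is attained by a Gaussian state if $K$ is injective and $Y>0$. Moreover ${\cal F}(\Phi;S_0)$ is convex in $S_0$, and}
\begin{equation}\label{tensor}
{\cal F}(\Phi_1\otimes\Phi_2;S_0)=\inf_{S_1+S_2=S_0}\big[{\cal F}(\Phi_1;S_1)+{\cal F}(\Phi_2;S_2)\big]\;.
\end{equation}
{\em In particular ${\cal F}(\Phi^{\otimes n};nS_0)=n\,{\cal F}(\Phi;S_0)$.}

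\step{Proof:} Equation~(\ref{conj}) is Theorem~1(b) with $k=1$. If $K$ is injective and $Y>0$, then $S(\Phi(\gamma_V))\geqslant\frac12\ln\det[2(KVK^T+Y)]$ diverges as $V\to\infty$, so the infimum is attained.

Equation~(\ref{linear}) can be averaged over a finite ensemble of inputs. The proof of Theorem~1(a) therefore applies unchanged when $S(\rho_i)$, $V(\rho_i)$ and $S(\Phi(\rho))$ are replaced by their ensemble averages. An ensemble of two nearly optimal Gaussian states gives convexity.

In Eq.~(\ref{tensor}), product inputs give the inequality $\leqslant$. For the converse it suffices, by Eq.~(\ref{conj}), to consider a joint input $\rho$ of finite energy. Repeat the proof of Theorem~1(a) with $k=1$ and the channels ${\cal E}_\eta\circ(\Phi_1\otimes\Phi_2)$. Restrict $V$ to be block diagonal for the two factors, and replace $V(\rho)$ in Eq.~(\ref{penalty}) by its block diagonal part. The full gradient of $E_t$ at such a $V$ is block diagonal, so it still vanishes at the minimizer. The matrix $H$ is block diagonal too, so the replacement does not affect Eq.~(\ref{linear}). The argument thus produces a product Gaussian input with entropy $S(\rho)$ and no larger output entropy. $\blacksquare$

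\section{Some explicit inequalities}\label{s:explicit}

For an $n$-mode state let $N(\rho)=g^{-1}(S(\rho)/n)$ be its entropy photon number. Consider $k$ independent inputs of $n$ modes each, with annihilation operators $a_{i\mu}$, and fix signs $\sigma_i=\pm1$. Put $\tilde a_{i\mu}=a_{i\mu}$ if $\sigma_i=1$, and $\tilde a_{i\mu}=a_{i\mu}^\dag$ if $\sigma_i=-1$. A complex $L\times k$ matrix $M$ with $M\diag(\sigma_i)M^\dag=\openone$ defines $L$ output ports,
\begin{equation}\label{network}
b_{l\mu}=\sum_iM_{li}\,\tilde a_{i\mu}\;,\qquad l=1,\dots,L\;,\quad\mu=1,\dots,n\;.
\end{equation}
Let $\Phi_M$ be the Gaussian channel which retains these ports. When all $\sigma_i=1$, it describes an arbitrary subset of the outputs of a passive interferometer.

\stat{Corollary 2.} {\em For all states $\rho_i$ of finite entropy,}
\begin{equation}\label{ZF}
S(\Phi_M(\rho_1\otimes\cdots\otimes\rho_k))\geqslant n\,\tr g(MDM^\dag)\;,\qquad D=\diag\Big(N(\rho_i)+\frac{1-\sigma_i}2\Big)\;,
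\end{equation}
{\em with equality when each $\rho_i$ is a product of $n$ identical thermal states.}

\step{Proof:} Let $\gamma_i$ be thermal with $N_i>0$ photons per mode, so that $G_i=\ln(1+1/N_i)\openone$. Let $D_0$ be the corresponding matrix $D$. The output $\Phi_M(\gamma)$ has entropy $n\tr g(MD_0M^\dag)$, and it is the Gibbs state of $\sum_{l,l',\mu}\beta_{ll'}b_{l\mu}^\dag b_{l'\mu}$ with $\beta=\ln[\openone+(MD_0M^\dag)^{-1}]$. Substituting Eq.~(\ref{network}) gives $K_i^TG'K_i=(M^\dag\beta M)_{ii}\openone$. Thus Theorem~2 applies with $r=1$, $c_1=1$, $H_i=0$ and $d_i=(M^\dag\beta M)_{ii}/\ln(1+1/N_i)$.

Monotonicity of the relative entropy between $\gamma$ and its displacements gives $K_i^TG'K_i\leqslant G_i$, i.e. $d_i\leqslant1$. Therefore
\begin{equation}
S(\Phi_M(\rho))\geqslant n\,\tr g(MD_0M^\dag)-\sum_i|S(\rho_i)-n\,g(N_i)|
\end{equation}
at finite energy, and by Lemma~3 at finite entropy. Now let $N_i\to N(\rho_i)$. $\blacksquare$

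\medskip
Equation~(\ref{ZF}) is a quantum form of the Zamir--Feder inequality~\cite{ZF}. For $M=(\sqrt\eta,\sqrt{1-\eta})$ it is the EPnI of Ref.~\cite{OAI}, now without the energy assumption. For the two-mode squeezer $b=\sqrt\kappa\,a_1+\sqrt{\kappa-1}\,a_2^\dag$ it is the conjectured amplifier EPnI,
\begin{equation}\label{amp}
N(\rho_{\rm out})\geqslant\kappa\,N(\rho_1)+(\kappa-1)\big[N(\rho_2)+1\big]\;.
\end{equation}
For instance, with $\kappa=2$ and two arbitrary pure inputs, the entropy power inequality~\cite{DMG} gives $S(\rho_{\rm out})\geqslant n\ln3$, while Eq.~(\ref{amp}) gives the exact minimum $n\ln4$. Independence is essential here, since an entangled pure input can undo the squeezer and leave a pure output.

The last application uses the fact that the same Gaussian state serves different channels. Let $h_\rho(q)$ and $h_\rho(p)$ be the differential entropies of the $n$ positions and of the $n$ momenta in the state $\rho$.

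\stat{Corollary 3.} {\em Every $n$-mode state of finite energy satisfies}
\begin{equation}\label{unc}
h_\rho(q)+h_\rho(p)\geqslant n\ln\big[\pi e\,(2N(\rho)+1)\big]\;,
\end{equation}
{\em with equality for products of identical thermal states.}

\step{Proof:} Let $\gamma=\gamma_V$ be given by Theorem~1(a) with $k=1$. Let $\Phi_s$ be the Gaussian channel which measures $q$ and prepares the coherent state with positions $sq$ and zero momenta. Put $C_s=n\ln s+\frac n2\ln\frac e{4\pi}$. The symplectic eigenvalues of $\Phi_s(\gamma)$ are $\sqrt{(s^2v_\mu+1/2)/2}$, where $v_\mu$ are the eigenvalues of the position block $V_{qq}$. Hence $S(\Phi_s(\gamma))=C_s+h_\gamma(q)+o(1)$ as $s\to\infty$.

We bound $S(\Phi_s(\rho))$ by its Wehrl entropy~\cite{WEHRL} with respect to squeezed coherent states of position variance $s$. This equals the differential entropy of $(sq+\sqrt{s+1/2}\,Z,\ \sqrt{1/2+1/(4s)}\,Z')$ minus $n\ln2\pi$, where $Z,Z'$ are independent standard normal vectors. So
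\begin{equation}
S(\Phi_s(\rho))\leqslant C_s+h_\rho\big(q+s^{-1}\sqrt{s+1/2}\,Z\big)+o(1)\;.
\end{equation}
Differential entropy is upper semicontinuous under weak convergence with convergent second moments. Equation~(\ref{main}) thus gives $h_\gamma(q)\leqslant h_\rho(q)$. In the same way $h_\gamma(p)\leqslant h_\rho(p)$, for the same $\gamma$.

Finally, $\det V_{qq}\det V_{pp}\geqslant\det V$ gives $h_\gamma(q)+h_\gamma(p)\geqslant\sum_\mu\ln(2\pi e\nu_\mu)$. The function~(\ref{varphi}) is concave and increasing, and $\sum_\mu\varphi(\ln\nu_\mu)=S(\rho)$. Hence $\sum_\mu\ln\nu_\mu\geqslant n\ln(N(\rho)+1/2)$. $\blacksquare$

\medskip
Equation~(\ref{unc}) is sharp at every entropy. At finite energy it implies both the bound $n\ln(\pi e)$ of Ref.~\cite{BBM} and the bound $S(\rho)+n\ln2\pi$ of Ref.~\cite{FL}.

\section{Conclusion}\label{s:conc}

Independent Bosonic inputs of finite energy can be replaced by Gaussian inputs with the same entropies without raising the output entropy of any Gaussian channel. At infinite energy the same holds asymptotically. This settles the conjecture of Ref.~\cite{GHLM} for all channels and inputs, and gives sharp photon-number inequalities for amplifiers and multiport networks. The Gaussian states of Theorem~1 come from a compactness argument, and we have no formula for them in general. We have also not classified the cases of equality.

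\end{document}
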